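# Steady Euler flows in three dimensions: concentration-cancellation and its failure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider sequences of solutions to the stationary incompressible Euler equations with locally bounded kinetic energy. In two dimensions, a theorem of DiPerna and Majda states that the weak limit is a solution whenever the vorticities $\boldsymbol\omega_n$ are bounded in $L^1$. We study the three-dimensional case. Without symmetry assumptions, we prove that the limit is a solution if $|\boldsymbol\omega_n|\log^{1/2}(e+|\boldsymbol\omega_n|)$ is equi-integrable. Then we show that an $L^1$ bound on this quantity is not enough, even for smooth unforced axisymmetric flows whose vorticities have one sign and converge strongly in $L^1$. Thus steady concentration-cancellation holds in $L(\log L)^\alpha$ exactly when $\alpha>1/2$. Finally, an explicit family of vortex sheets shows that a $BV$ bound on the velocity is not enough either.

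## 1. Introduction

Vortex sheets and thin vortex tubes are the typical structures of flows at high Reynolds number. Their kinetic energy and total vorticity are finite, but these bounds do not prevent the energy of an approximating sequence from concentrating on small sets. One then has to decide whether the weak limit still obeys the equations of motion. When it does so in spite of the loss of energy, one speaks of *concentration-cancellation* (see Refs. [10, 11]). Here we are concerned with this phenomenon for steady flows in three dimensions.

Let $\Omega\subset\mathbb R^3$ be open. We consider velocities $\mathbf u_n$ and pressures $P_n$ satisfying
$$
\operatorname{div}(\mathbf u_n\otimes\mathbf u_n)+\nabla P_n=\mathbf f_n,\qquad \operatorname{div}\mathbf u_n=0\qquad\text{in }\Omega, \tag{1.1}
$$
where the forces $\mathbf f_n$ converge and $\mathbf u_n\rightharpoonup\mathbf u$ in $L^2_{loc}(\Omega)$. The question is which bounds on $\boldsymbol\omega_n=\operatorname{curl}\mathbf u_n$ ensure that $\mathbf u$ solves the limit equation. Some bound is needed, since weak stationary solutions are very flexible (see Ref. [5], and Ref. [23] for the viscous case).

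In two dimensions the answer is classical. DiPerna and Majda [11] proved that an $L^1$ bound on the vorticity suffices, for forces converging weakly in $L^1$. Their test functions are designed to shield the concentration set. Bounded domains are treated in Ref. [3], and another proof, with a sharp condition on the forces, is given in Ref. [20]. For time-dependent planar flows we refer to Refs. [1, 24], to Delort's theorem on vorticities of one sign [8], and to its extension to equi-integrable vorticities [22].

In three dimensions, the general criteria that we know of exclude concentration altogether (see Refs. [12, 18]). On the Lebesgue scale they require $\boldsymbol\omega_n$ to be bounded in $L^p$ with $p>6/5$. For axisymmetric flows without swirl and with vorticity of one sign, Delort [9] observed that a concentration of energy would prevent the limit from being a solution. Jiu and Xin [16] studied steady flows in this class, obtaining criteria for strong convergence and restrictions on the location of concentration points. To our knowledge, it has remained open whether the theorem of DiPerna and Majda holds in three dimensions, even in this symmetric class.

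Our main counterexample is made of thin vortex rings. A single steady ring was constructed by Fraenkel [14], and clusters of a fixed number of rings are obtained in Ref. [2]. For the dynamics of thin rings see Refs. [4, 7]. We need an unbounded number of rings, of widely different strengths and thicknesses, with estimates that do not depend on their number.

We give both a positive and a negative result, and the two meet at the space $L(\log L)^{1/2}$. The positive one rests on the compactness of the velocities on typical planes, together with a mollifier whose second derivatives are carried by finitely many planes. The negative one uses the fact that a ring of circulation $\Gamma$ and core radius $e^{-\ell}$ has energy of order $\Gamma^2\ell$ and speed of order $\Gamma\ell$. If $\Gamma\to0$ at fixed energy, as for the planar phantom vortices of Ref. [10], the ring can stay at rest only in a counterflow of order $1/\Gamma$. We produce this counterflow by a geometric chain of stronger rings. In the limit the last rings disappear, but the force that they exert on the chain does not.

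Section 2 fixes the notation and the assumptions, and Section 3 states the main results. In Section 4 we introduce the problem with finitely many rings, which provides the approximating sequence of the counterexample. All proofs are in Section 5, except for a few tools collected in the Appendix.

## 2. Notation and functional setting

We denote by $\mathcal V(\Omega)$ the space of smooth solenoidal fields with compact support in $\Omega$, and we set
$$
\Lambda(t):=t\log^{1/2}(e+t),\qquad t\ge0 .
$$
This function is increasing and convex, and $\Lambda(2t)\le4\Lambda(t)$. A sequence $h_n\geq 0$ is equi-integrable on a bounded set if $\sup_n\int_{\{h_n>N\}}h_n\to0$ as $N\to\infty$. Forces are written in divergence form.

**Definition 2.1.** Let $\mathbf F\in L^1_{loc}(\Omega;\mathbb R^{3\times3})$. A field $\mathbf u\in L^2_{loc}(\Omega)$ is a weak solution with force $\operatorname{div}\mathbf F$ if $\operatorname{div}\mathbf u=0$ and
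$$
\int_\Omega(\mathbf u\otimes\mathbf u-\mathbf F):\nabla\boldsymbol\varphi\,d\mathbf x=0\qquad\forall\,\boldsymbol\varphi\in\mathcal V(\Omega).
$$
It is *unforced* if $\mathbf F=0$.

The assumptions of the positive result are the following:

**(H1)** $\mathbf u_n$ is a weak solution with force $\operatorname{div}\mathbf F_n$, and $\mathbf u_n\rightharpoonup\mathbf u$ in $L^2_{loc}(\Omega)$;

**(H2)** $\mathbf F_n\rightharpoonup\mathbf F$ in $L^1_{loc}(\Omega)$;

**(H3)** $\operatorname{curl}\mathbf u_n\in L^1_{loc}(\Omega)$, and $\Lambda(|\operatorname{curl}\mathbf u_n|)$ is equi-integrable on compact subsets of $\Omega$.

For the counterexamples we use cylindrical coordinates $(r,\theta,z)$, and $x=(r,z)$ denotes a point of the half-plane $\Pi=\{r>0\}$. A stream function $\psi$ on $\Pi$ defines the axisymmetric field without swirl
$$
\mathbf u=\frac1r\left(-\partial_z\psi\,\mathbf e_r+\partial_r\psi\,\mathbf e_z\right),\qquad \operatorname{curl}\mathbf u=\omega\,\mathbf e_\theta,\qquad \Delta\psi-\frac1r\partial_r\psi=-r\omega, \tag{2.1}
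$$
where $\Delta=\partial_r^2+\partial_z^2$. Given $W\in\mathbb R$ and a compactly supported $\omega\in L^1(\Pi)$, the *flow generated by* $(\omega,W)$ is (2.1) with
$$
\psi(x)=\int_\Pi G(x,\bar x)\omega(\bar x)\,d\bar x-\frac W2r^2,\qquad 
G(x,\bar x)=\frac{r\bar r}{2\pi}\int_0^\pi\frac{\cos\vartheta\,d\vartheta}{\sqrt{|x-\bar x|^2+2r\bar r(1-\cos\vartheta)}}>0 .
$$
Then $\mathbf u+W\mathbf e_z$ is the Biot–Savart field of $\omega\mathbf e_\theta$ (see Ref. [17]). For bounded $\omega$ we have
$$
\int_{\mathbb R^3}|\mathbf u+W\mathbf e_z|^2d\mathbf x=2\pi\iint G(x,\bar x)\omega(x)\omega(\bar x)\,dx\,d\bar x. \tag{2.2}
$$
If $\omega\in C_c^\infty(\Pi)$, then $\operatorname{curl}(\mathbf u\cdot\nabla\mathbf u)=r\,\mathbf u\cdot\nabla(\omega/r)\,\mathbf e_\theta$. Hence $\mathbf u$ is a smooth unforced solution in $\mathbb R^3$ whenever $\omega/r$ is locally a smooth function of $\psi$.

In terms of Legendre functions, $G=\frac{\sqrt{r\bar r}}{2\pi}Q_{1/2}(t)$ with $t=1+\frac{|x-\bar x|^2}{2r\bar r}$. The function $Q_{1/2}(t)+\frac12P_{1/2}(t)\log(t-1)$ extends analytically across $t=1$, and $P_{1/2}(1)=1$ (see Ref. [19], Chapter 14). Therefore there are $A_1,A_2\in C^\infty(\Pi\times\Pi)$ such that
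$$
G=-\frac{A_1}{2\pi}\log|x-\bar x|+A_2,\qquad A_1(x,x)=r,\qquad \nabla_xA_1(x,\bar x)\big|_{\bar x=x}=\left(\tfrac12,0\right). \tag{2.3}
$$

Finally, let $\sigma_a$ be the arclength measure on the circle $\mathcal C_a=\{r=a,\ z=0\}$. Since $\mathbf e_\theta\otimes\mathbf e_\theta:\nabla\boldsymbol\varphi=(\varphi_r+\partial_\theta\varphi_\theta)/r$, we have
$$
\int\mathbf e_\theta\otimes\mathbf e_\theta:\nabla\boldsymbol\varphi\,d\sigma_a=\frac1a\int\varphi_r\,d\sigma_a. \tag{2.4}
$$

**Remark 2.1.** The right-hand side of (2.4) does not vanish identically on $\mathcal V(\mathbb R^3)$. Indeed, by cutting off a vector potential we find $\boldsymbol\varphi\in\mathcal V(\mathbb R^3)$ which equals $r\mathbf e_r-2z\mathbf e_z$ near $\mathcal C_a$. Thus a radial force on a circle cannot be absorbed into the pressure.

## 3. Main theoretical results

We begin with the cancellation result.

**Theorem 3.1.** *Let $\Omega\subset\mathbb R^3$ be open and simply connected, and let (H1)–(H3) hold. Then $\mathbf u$ is a weak solution with force $\operatorname{div}\mathbf F$.*

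**Remark 3.1.** The assumptions do not imply strong convergence. If $\mathbf U$ is a smooth compactly supported steady flow [15], the fields $n^{3/2}\mathbf U(n\mathbf x)$ satisfy (H1)–(H3), have constant energy and converge weakly to zero.

**Remark 3.2.** Forces $\mathbf f_n$ which are bounded in $L^1_{loc}$ and converge as distributions are covered. Indeed, the proof is local, and on a ball we may take $\mathbf F_n=\nabla\Delta^{-1}(\chi\mathbf f_n)$, with a cut-off $\chi$ and the three-dimensional Laplacian. These fields converge in $L^1_{loc}$. Inviscid limits of steady Navier–Stokes flows are covered as well, because $\nu_n\Delta\mathbf u_n$ is the divergence of a matrix field bounded pointwise by $C\nu_n|\operatorname{curl}\mathbf u_n|$.

The equi-integrability in (H3) cannot be replaced by boundedness.

**Theorem 3.2.** *There exist $W,\kappa>0$ and nonnegative functions $\omega_n\in C_c^\infty(\Pi)$, supported in $[1,3]\times[-1,1]$, such that the flows $\mathbf u_n$ generated by $(\omega_n,W)$ have the following properties:*

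1. *each $\mathbf u_n$ is a smooth unforced solution in $\mathbb R^3$;*
2. *$\sup_n\big(\|\mathbf u_n+W\mathbf e_z\|_{L^2(\mathbb R^3)}+\int_\Pi\Lambda(\omega_n)\,dx\big)<\infty$;*
3. *$\mathbf u_n\rightharpoonup\mathbf u$ in $L^2_{loc}(\mathbb R^3)$, and $\operatorname{curl}\mathbf u_n\to\operatorname{curl}\mathbf u$ strongly in $L^1(\mathbb R^3)$;*
4. *$|\mathbf u_n-\mathbf u|^2\rightharpoonup\kappa\sigma_2$ as measures, and*
$$
\int_{\mathbb R^3}\mathbf u\otimes\mathbf u:\nabla\boldsymbol\varphi\,d\mathbf x=\frac\kappa4\int\varphi_r\,d\sigma_2\qquad\forall\,\boldsymbol\varphi\in\mathcal V(\mathbb R^3). \tag{3.1}
$$

*In particular, $\mathbf u$ is not an unforced weak solution.*

A local bound on $\int|\boldsymbol\omega_n|\log^\alpha(e+|\boldsymbol\omega_n|)$ with $\alpha>1/2$ implies (H3). The two theorems therefore give

**Corollary 3.1.** *Let $\alpha\ge0$. The following are equivalent:*

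- *every weak $L^2_{loc}$ limit of smooth unforced solutions in $\mathbb R^3$, with vorticities locally bounded in $L(\log L)^\alpha$, is an unforced weak solution;*
- *$\alpha>1/2$.*

**Remark 3.3.** The case $\alpha=0$ shows that the steady theorem of Ref. [11] has no three-dimensional analogue. The sequence of Theorem 3.2 has both properties which separately give cancellation in the plane, namely a sign [8] and equi-integrability [22]. It also shows that the concentration discussed in Refs. [9, 16] does occur for exact steady flows which tend to a uniform stream at infinity.

The rings of Theorem 3.2 store their energy over many scales. A second mechanism, involving swirl, works even if the whole velocity gradient is bounded as a measure.

**Theorem 3.3.** *There exist bounded, piecewise smooth, axisymmetric unforced weak solutions $\mathbf u_\delta$ in $\mathbb R^3$, $0<\delta<1$, which are bounded in $L^2(\mathbb R^3)\cap BV_{loc}(\mathbb R^3)$ uniformly in $\delta$. As $\delta\to0$ they converge weakly in $L^2(\mathbb R^3)$ to a field $\mathbf u$ such that*
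$$
\int_{\mathbb R^3}\mathbf u\otimes\mathbf u:\nabla\boldsymbol\varphi\,d\mathbf x=-\frac\pi2\int\varphi_r\,d\sigma_1\qquad\forall\,\boldsymbol\varphi\in\mathcal V(\mathbb R^3). \tag{3.2}
$$

**Remark 3.4.** Here $\mathbf u$ is the classical potential flow through a circular aperture [17], with the wall replaced by a vortex sheet. The right-hand side of (3.2) is due to the suction at the edge. For $\delta>0$ this suction is balanced by the centrifugal force of a thin jet running along the edge.

## 4. The approximating problem

Fix $n\ge1$, $W\ge1$, distinct radii $r_1,\dots,r_n\in[1,2]$ and circulations $\Gamma_j>0$ with $\sum_j\Gamma_j\le1$. Set $x_j=(r_j,0)$. We look for a steady flow generated by $(\omega,W)$, where
$$
\omega(x)=\sum_{j=1}^n\frac{\Gamma_j}{\varepsilon_j^2}\,w_j\Big(\frac{x-x_j}{\varepsilon_j}\Big),\qquad \varepsilon_j=e^{-\ell_j}. \tag{4.1}
$$
The positions and the circulations are prescribed. The unknowns are the profiles $w_j$ and the core sizes $\varepsilon_j$. We define
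$$
d_j:=\min\big(\{1\}\cup\{|r_j-r_k|:k\ne j\}\big),\qquad V_j:=W-\frac1{r_j}\sum_{k\ne j}\Gamma_k\,\partial_rG(x_j,x_k),\qquad L_j:=\frac{4\pi r_jV_j}{\Gamma_j},
$$
where $\partial_r$ acts on the first argument. Thus $V_j$ is the downward speed produced at $x_j$ by the stream and by the other rings. According to Kelvin's formula, ring $j$ should be at rest when $\ell_j\approx L_j$. Given $\eta>0$, we assume

**(H4)** $V_j\ge1$ and $e^{-L_j/2}\le\eta\,\Gamma_jd_j^2/W$ for $j=1,\dots,n$.

The following result is proved in Section 5.4.

**Theorem 4.1.** *There exist absolute constants $\eta\in(0,1/12]$ and $C>0$ with the following property. If (H4) holds, then there are $\ell_j\in[L_j/2,2L_j]$ and nonnegative $w_j\in C_c^\infty(\mathbb R^2)$ with*
$$
\operatorname{supp}w_j\subset\{|y|\le2\},\qquad\int w_j\,dy=1,\qquad\|w_j\|_{C^1}\le C,
$$
*such that the flow generated by $(\omega,W)$, with $\omega$ as in (4.1), is a smooth unforced solution in $\mathbb R^3$.*

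**Remark 4.1.** For $\ell_j\ge L_j/2$, (H4) gives $\varepsilon_j\le d_j/12$. Hence the discs $D_j:=\{|x-x_j|\le3\varepsilon_j\}$ lie in a fixed compact subset of $\Pi$, and
$$
|x-\bar x|\ge\tfrac12|r_j-r_k|\qquad\text{for }x\in D_j,\ \bar x\in D_k,\ j\ne k. \tag{4.2}
$$

## 5. Proofs of the main theoretical results

### 5.1 Proof of Theorem 3.1

Following the idea of shielding [11], we arrange to integrate the quadratic term only over sets which miss the concentrations. In our case these sets are pieces of planes.

**Lemma 5.1.** *Let $\mathbf v_n\rightharpoonup\mathbf v$ in $L^2(\mathbb R^3)$, with supports in a fixed ball. Set $\mathbf g_n=(\operatorname{div}\mathbf v_n,\operatorname{curl}\mathbf v_n)$ and suppose that $\Lambda(|\mathbf g_n|)$ is equi-integrable. Then, for every unit vector $\mathbf e$, the functions*
$$
m_n(t):=\|\mathbf v_n-\mathbf v\|_{L^2(\{\mathbf x\cdot\mathbf e=t\})}
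$$
*converge to zero in measure on $\mathbb R$.*

*Proof.* By the Dunford–Pettis theorem, $\mathbf g_n$ converges weakly in $L^1$ to $\mathbf g=(\operatorname{div}\mathbf v,\operatorname{curl}\mathbf v)$. By convexity, $\Lambda(|\mathbf g|)\in L^1$. Subtracting $\mathbf v$, we may thus assume that $\mathbf v=0$. We may also take $\mathbf e=\mathbf e_3$. Write $\mathbf x=(x',t)$ and denote by a hat the Fourier transform in $x'$.

We have
$$
-\Delta\mathbf v_n=\operatorname{curl}\operatorname{curl}\mathbf v_n-\nabla\operatorname{div}\mathbf v_n. \tag{5.1}
$$
Hence $\mathbf v_n$ is the convolution of $\mathbf g_n$ with a locally integrable kernel. By the Kolmogorov–Riesz theorem, $\mathbf v_n\to0$ in $L^1(\mathbb R^3)$. For each fixed $J\geq 0$, it follows that
$$
\int_{\mathbb R}\|\hat{\mathbf v}_n(\cdot,t)\|_{L^2(|\xi|<2^J)}\,dt\le C2^J\|\mathbf v_n\|_{L^1}\to0. \tag{5.2}
$$

We turn to the high frequencies. The Green function of $|\xi|^2-\partial_t^2$ is $e^{-|\xi||t|}/(2|\xi|)$, so (5.1) yields
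$$
|\hat{\mathbf v}_n(\xi,t)|\le C\int_{\mathbb R}e^{-|\xi||t-s|}\,|\hat{\mathbf g}_n(\xi,s)|\,ds\qquad\text{for a.e. }(\xi,t).
$$
Let $E_j=\{2^j\le|\xi|<2^{j+1}\}$ and $a_{n,j}(s)=2^{-j}\|\hat{\mathbf g}_n(\cdot,s)\|_{L^2(E_j)}$. Minkowski's inequality gives
$$
\|\hat{\mathbf v}_n(\cdot,t)\|_{L^2(E_j)}\le C\int_{\mathbb R}2^je^{-2^j|t-s|}a_{n,j}(s)\,ds\le C\,\mathcal Ma_{n,j}(t),
$$
where $\mathcal M$ is the maximal operator on $\mathbb R$. By Theorem 6.1, for every $\lambda>0$,
$$
\Big|\Big\{t:\|\hat{\mathbf v}_n(\cdot,t)\|_{L^2(|\xi|\ge2^J)}>\lambda\Big\}\Big|\le\frac C\lambda I_{n,J},\qquad I_{n,J}:=\int_{\mathbb R}\Big(\sum_{j\ge J}a_{n,j}(s)^2\Big)^{1/2}ds. \tag{5.3}
$$

Split $\mathbf g_n$ into its parts on $\{|\mathbf g_n|\le N\}$ and on $\{|\mathbf g_n|>N\}$. On each plane we estimate the first part in $L^2(\mathbb R^2)$, and the second in $H^{-1}(\mathbb R^2)$ by Lemma 6.1. Since $s$ ranges over a bounded interval, we obtain, for all $N,\delta>0$,
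$$
I_{n,J}\le C2^{-J}N+C\delta+C_\delta\int_{\{|\mathbf g_n|>N\}}\Lambda(|\mathbf g_n|)\,d\mathbf x .
$$
Letting $J\to\infty$, then $N\to\infty$, and then $\delta\to0$, we find that $\sup_nI_{n,J}\to0$ as $J\to\infty$. The assertion follows from (5.2), (5.3) and Plancherel's theorem. ∎

We can now prove the theorem. Fix a ball $B\Subset\Omega$ and $\chi\in C_c^\infty(\Omega)$ equal to one on an open neighbourhood $B'$ of $\overline B$. The fields $\mathbf v_n=\chi\mathbf u_n$ and $\mathbf v=\chi\mathbf u$ satisfy the assumptions of Lemma 5.1. This follows from (H3) and from the $L^2$ bound, since $\Lambda(t)=o(t^2)$ at infinity.

Let
$$
K(\mathbf x)=c\,\big(1-\max_i|x_i|\big)_+,\qquad\int K=1,\qquad K_h=h^{-3}K(\cdot/h),
$$
with $h$ so small that $\overline B+\operatorname{supp}K_h\subset B'$. The function $K_h$ is continuous and piecewise affine. Hence each $\partial_i\partial_jK_h$ is a finite linear combination of area measures of flat polygons. For a matrix field $\mathbf T$, set
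$$
\mathcal D_h\mathbf T:=K_h*\operatorname{curl}\operatorname{div}\mathbf T .
$$
The components of $\mathcal D_h\mathbf T$ are linear combinations of the functions $(\partial_i\partial_jK_h)*T_{kl}$. In particular, $\mathcal D_h$ is bounded from $L^1(B')$ to $L^1(B)$. Using curls as test functions in Definition 2.1, we get
$$
\mathcal D_h(\mathbf u_n\otimes\mathbf u_n)=\mathcal D_h\mathbf F_n\qquad\text{a.e. in }B. \tag{5.4}
$$
By (H2), the right-hand side converges weakly in $L^1(B)$ to $\mathcal D_h\mathbf F$.

Let $\Sigma\subset\{\mathbf x\cdot\mathbf e=b\}$ be one of the polygons. For a.e. $\mathbf y\in B$ and $t=\mathbf y\cdot\mathbf e-b$, we have
$$
\int_{\mathbf y-\Sigma}|\mathbf u_n\otimes\mathbf u_n-\mathbf u\otimes\mathbf u|\,d\mathcal H^2\le m_n(t)\Big(m_n(t)+2\|\mathbf v\|_{L^2(\{\mathbf x\cdot\mathbf e=t\})}\Big).
$$
The last norm is finite for a.e. $t$. By Lemma 5.1, the left-hand side of (5.4) therefore converges in measure on $B$ to $\mathcal D_h(\mathbf u\otimes\mathbf u)$.

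If a sequence converges both in measure and weakly in $L^1$, the two limits agree, by Egorov's theorem. Hence $\mathcal D_h(\mathbf u\otimes\mathbf u-\mathbf F)=0$ in $B$. Letting $h\to0$ and varying $B$, we obtain
$$
\operatorname{curl}\operatorname{div}(\mathbf u\otimes\mathbf u-\mathbf F)=0\qquad\text{in }\Omega .
$$
Since $\Omega$ is simply connected, $\operatorname{div}(\mathbf u\otimes\mathbf u-\mathbf F)$ is a gradient. The constraint $\operatorname{div}\mathbf u=0$ passes to the weak limit, and the theorem is proved. ∎

### 5.2 Proof of Theorem 3.2

**The chain of rings.** We apply Theorem 4.1 with
$$
\Gamma_j=2^{-j},\qquad r_j=2-4^{-j},\qquad j=1,\dots,n .
$$
For $j\neq k$ we have $|r_j-r_k|\ge\frac34\,4^{-\min\{j,k\}}$, so that $d_j\ge4^{-j-1}$. By (2.3),
$$
-\frac1{r_j}\partial_rG(x_j,x_k)=\frac1{2\pi(r_j-r_k)}+O(k),
$$
with an absolute constant. Moreover,
$$
\frac{\Gamma_k}{r_j-r_k}=\frac{2^j}{2^{j-k}-2^{k-j}} .
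$$
This expression is odd in $j-k$, so the rings on the two sides of ring $j$ cancel in pairs. Precisely, set
$$
S_p:=\sum_{m\ge p}\frac1{2^m-2^{-m}},\qquad 2^{1-p}\le S_p\le\tfrac43\,2^{1-p}\quad(p\ge1).
$$
Then
$$
\sum_{k\ne j}\frac{\Gamma_k}{r_j-r_k}=2^j\big(S_{n-j+1}-S_j\big).
$$
Since $2^jS_j\le8/3$ and $\sum_kk\,2^{-k}<\infty$, we obtain $V_j=W+\frac{2^j}{2\pi}S_{n-j+1}+O(1)$, uniformly in $j$, $n$ and $W$. Thus, for $W$ large,
$$
\frac W2+\frac{2^{2j-n}}{2\pi}\le V_j\le2W+2^{2j-n}. \tag{5.5}
$$
In particular $L_j\ge2\pi W2^j$, while $\Gamma_jd_j^2\ge2^{-5j-4}$. We can therefore fix $W$ so large that (H4) holds for every $n$.

Let $\omega_n=\sum_{j\le n}\omega_{n,j}$ be the vorticity (4.1) given by Theorem 4.1, with parameters $\ell_{n,j}$ and profiles $w_{n,j}$. Let $\psi_n$ and $\mathbf u_n$ be the corresponding stream function and flow, and set $\mathbf v_n=\mathbf u_n+W\mathbf e_z$. Property 1 holds, and so does the condition on the supports. From (5.5) we get
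$$
C^{-1}\big(2^{-j}+2^{j-n}\big)\le\Gamma_j^2\ell_{n,j}\le C\big(2^{-j}+2^{j-n}\big). \tag{5.6}
$$
Here and below the constants may depend on $W$, but not on $j$ or $n$.

**Uniform bounds.** Since $\omega_{n,j}\le Ce^{2\ell_{n,j}}$ and the cores are disjoint, (5.6) gives
$$
\int_\Pi\Lambda(\omega_n)\,dx\le C\sum_{j\le n}\Gamma_j\ell_{n,j}^{1/2}\le C\sum_{j\le n}\big(2^{-j/2}+2^{(j-n)/2}\big)\le C .
$$
By (2.3) and (4.2),
$$
\iint G\,\omega_{n,j}\,\omega_{n,j}=\Gamma_j^2\Big(\frac{r_j\ell_{n,j}}{2\pi}+O(1)\Big),\qquad\iint G\,\omega_{n,j}\,\omega_{n,k}\le C\,\Gamma_j\Gamma_k\min\{j,k\}\quad(j\ne k). \tag{5.7}
$$
By (2.2) and (5.6), $\mathbf v_n$ is bounded in $L^2(\mathbb R^3)$. This proves property 2.

**Convergence.** For fixed $j$, the sequence $\ell_{n,j}$ is bounded by (5.6), and $w_{n,j}$ is bounded in $C^1$. Along a diagonal subsequence, which we keep indexing by $n$, each $\omega_{n,j}$ converges uniformly to a function $\omega_{\infty,j}$. Set $\omega=\sum_j\omega_{\infty,j}$.

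The rings with $j>J$ have total circulation at most $2^{-J}$. Their supports shrink to the point $(2,0)$ as $J\to\infty$, uniformly in $n$. Hence $\omega_n\to\omega$ in $L^1(\Pi)$, and uniformly outside every neighbourhood of $(2,0)$.

Let $\mathbf u$ be the flow generated by $(\omega,W)$, with stream function $\psi$, and set $\mathbf v=\mathbf u+W\mathbf e_z$. By the Biot–Savart formula, $\mathbf v_n\to\mathbf v$ in $L^1_{loc}(\mathbb R^3)$, and also in $L^2$ of the complement of every neighbourhood of $\mathcal C_2$. Thus $\mathbf v_n\rightharpoonup\mathbf v$ in $L^2(\mathbb R^3)$, which gives property 3. Passing to a further subsequence and using axisymmetry, we have
$$
|\mathbf u_n-\mathbf u|^2\rightharpoonup\kappa\sigma_2,\qquad 4\pi\kappa=\lim_{n\to\infty}\|\mathbf v_n\|_{L^2}^2-\|\mathbf v\|_{L^2}^2 .
$$

We claim that $\kappa>0$. By (5.6) and (5.7), $2\pi\iint G\,\omega_{n,n}\,\omega_{n,n}\ge c>0$ for large $n$. Let $\mathbf v^{J}$ be the Biot–Savart field of $\sum_{j\le J}\omega_{\infty,j}\,\mathbf e_\theta$. Since $G>0$, in (2.2) we may keep only the first $J$ rings and the self-interaction of the last one. This yields
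$$
\lim_{n\to\infty}\|\mathbf v_n\|_{L^2}^2\ge\|\mathbf v^J\|_{L^2}^2+c\qquad\forall\,J .
$$
As $J\to\infty$, $\mathbf v^J\to\mathbf v$ in $L^1_{loc}$. By Fatou's lemma, $4\pi\kappa\ge c$.

**The limit equation.** This step follows Delort [9]. Let $\chi\in C_c^\infty(\Pi)$ be equal to one near $(2,0)$, and set $\phi_n=\chi(\psi_n-\psi)\in H^1(\mathbb R^2)$. By (2.3), $\psi_n\to\psi$ in $W^{1,1}_{loc}(\Pi)$. Hence (2.1) gives $\Delta\phi_n\to0$ in $L^1$. By Lemma 6.2,
$$
(\partial_r\phi_n)^2-(\partial_z\phi_n)^2\to0,\qquad\partial_r\phi_n\,\partial_z\phi_n\to0
$$
as distributions. The defect is therefore isotropic in the meridian plane:
$$
\mathbf u_n\otimes\mathbf u_n\rightharpoonup\mathbf u\otimes\mathbf u+\frac\kappa2\,(\mathbf I-\mathbf e_\theta\otimes\mathbf e_\theta)\,\sigma_2 .
$$
We test with $\nabla\boldsymbol\varphi$, where $\boldsymbol\varphi\in\mathcal V(\mathbb R^3)$. The left-hand side gives zero for every $n$, and $\mathbf I:\nabla\boldsymbol\varphi=0$. Then (2.4) yields (3.1). By Remark 2.1, $\mathbf u$ is not an unforced weak solution. ∎

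### 5.3 Proof of Theorem 3.3

We use the oblate spheroidal coordinates
$$
r=\sqrt{(1+\xi^2)(1-\zeta^2)},\qquad z=\xi\zeta,\qquad\xi\in\mathbb R,\quad0<\zeta\le1 .
$$
They cover the complement of $S=\{z=0,\ r\ge1\}$, and both sides of $S$ correspond to $\zeta=0$. For any function $\phi$,
$$
|\nabla\phi|^2=\frac{(1+\xi^2)\phi_\xi^2+(1-\zeta^2)\phi_\zeta^2}{\xi^2+\zeta^2}. \tag{5.8}
$$

The stream function $\zeta$ defines the aperture flow $\mathbf u=-\nabla\arctan\xi$. Away from $\mathcal C_1$, it is smooth up to either side of $S$, and $|\mathbf u|+|\mathbf x||\nabla\mathbf u|=O(|\mathbf x|^{-2})$ at infinity. If $\xi=\sinh a$ and $\zeta=\sin b$, then $r+iz=\cosh(a+ib)$. Hence, near the edge, $\xi$ and $\zeta$ are smooth functions of $\sqrt{r-1+iz}$. Denoting by $\rho$ the distance from $\mathcal C_1$, we have there
$$
C^{-1}\rho\le\xi^2+\zeta^2\le C\rho,\qquad|\nabla^k\mathbf u|\le C_k\,\rho^{-1/2-k}. \tag{5.9}
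$$

The fields $\lambda^2\mathbf u(\lambda\mathbf x)$ are irrotational and solenoidal, with stream functions $\zeta(\lambda r,\lambda z)$. Differentiating at $\lambda=1$, we see that
$$
\tilde{\mathbf u}_\delta:=\mathbf u+\delta\,(2\mathbf u+\mathbf x\cdot\nabla\mathbf u)
$$
is irrotational and solenoidal outside $S$. Since $|\mathbf x|^2=1+\xi^2-\zeta^2$, its stream function is
$$
\psi_\delta=\zeta-\delta\,\frac{\zeta(1-\zeta^2)}{\xi^2+\zeta^2}=\frac{\zeta E}{\xi^2+\zeta^2},\qquad E:=\xi^2+c^2\zeta^2-\delta,\qquad c:=\sqrt{1+\delta}.
$$
On $\{E=0\}$ we have $\xi^2+\zeta^2=\delta(1-\zeta^2)$ and $1+\xi^2=c^2(1-\zeta^2)$. Setting $s=r/c$ and using (5.8), we find on this set
$$
s=1-\zeta^2,\qquad z^2=(r-c^{-1})(c-r),\qquad|\nabla E|=2c,\qquad|\tilde{\mathbf u}_\delta|^2=\frac{4(1-s)}{\delta^2s^4}. \tag{5.10}
$$
Thus $\{E=0\}$ bounds a solid torus $T_\delta\supset\mathcal C_1$, whose cross-section is a disc of diameter $\delta/c$.

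Outside $T_\delta$ we set $\mathbf u_\delta=\tilde{\mathbf u}_\delta$ and $P_\delta=-|\tilde{\mathbf u}_\delta|^2/2$. Inside $T_\delta$ we set
$$
\mathbf u_\delta=v(r)\,\mathbf e_\theta,\qquad P_\delta=-\frac{2(1-s)}{\delta^2s^4},\qquad v^2:=r\,\partial_rP_\delta=\frac{2(4-3s)}{\delta^2s^4}>0 .
$$
The unforced equations hold classically in both regions. The interfaces are $\partial T_\delta$ and $S\setminus T_\delta$. On both of them $\psi_\delta=0$, so the normal velocity vanishes from either side. The pressure is continuous across $\partial T_\delta$ by (5.10), and across $S\setminus T_\delta$ because $\psi_\delta$ is even in $z$. By the divergence theorem, $\mathbf u_\delta$ is an unforced weak solution.

Outside $T_\delta$ we have $\rho\ge\delta/C$. Hence (5.9) gives there, near the edge,
$$
|\mathbf u_\delta|+\rho|\nabla\mathbf u_\delta|\le C\rho^{-1/2}.
$$
This bounds the exterior energy, the exterior gradient in $L^1_{loc}$, and the jump across $S\setminus T_\delta$ in $L^1_{loc}(S)$. In $T_\delta$ we have $|\mathbf u_\delta|+|\nabla\mathbf u_\delta|\le C/\delta$. The torus has volume $O(\delta^2)$ and boundary area $O(\delta)$. The uniform bounds in $L^2$ and $BV_{loc}$ follow.

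By dominated convergence, $\mathbf u_\delta\mathbf 1_{\mathbb R^3\setminus T_\delta}\to\mathbf u$ in $L^2(\mathbb R^3)$. The interior part converges weakly to zero, and the integral of $v^2$ over the cross-section tends to $\pi/2$. Hence
$$
\mathbf u_\delta\otimes\mathbf u_\delta\rightharpoonup\mathbf u\otimes\mathbf u+\frac\pi2\,\mathbf e_\theta\otimes\mathbf e_\theta\,\sigma_1 ,
$$
and (3.2) follows from (2.4). ∎

### 5.4 Proofs of Section 4

As is usual for thin vortices (cf. Refs. [2, 14]), we first solve the equation in each core up to a multiplier, and then make the multipliers vanish. Here the second step is achieved by adjusting the core sizes.

#### 5.4.1 Preliminary results

Let $\mathbb D=\{y\in\mathbb R^2:|y|\le3\}$. Let $X$ be the space of continuous functions on $\mathbb D$ which are even in $y_2$, with the sup norm. For $w\in X$ we set
$$
\mathcal Nw(y)=-\frac1{2\pi}\int_{\mathbb D}\log|y-y'|\,w(y')\,dy'.
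$$
The nondegeneracy argument below is of a familiar type (see Ref. [6] for power nonlinearities).

**Lemma 5.2.** *There exist a nonnegative $\beta\in C^\infty(\mathbb R)$ and constants $\delta_0,C_0>0$ with the following property. For $h,k\in X$ with $\|h\|+\|k\|\le\delta_0$, there is $(w,\mu,\lambda)\in X\times\mathbb R^2$, depending continuously on $(h,k)$, such that*
$$
w=(1+k)\,\beta(\mathcal Nw+\mu+\lambda y_1+h),\qquad\int w\,dy=1,\qquad\int y_1w\,dy=0. \tag{5.11}
$$
*Moreover, $0\le w\le C_0$, $w=0$ for $|y|\ge2$, and $|\mu|+|\lambda|\le C_0(\|h\|+\|k\|)$.*

*Proof.* We first choose the profile. Let $\beta_0$ be smooth and nondecreasing, zero on $(-\infty,0]$ and positive on $(0,\infty)$. For $a>0$, let $U_a(\rho)$, $\rho=|y|$, be the radial solution of $-\Delta U_a=\beta_0(U_a)$ with $U_a(0)=a$. The function $\rho U_a'$ is negative and nonincreasing for $\rho>0$. Hence $U_a$ has a unique zero $R_a$, and
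$$
U_a(\rho)=-\frac{m(a)}{2\pi}\log\frac\rho{R_a}\quad\text{for }\rho\ge R_a,\qquad m(a):=\int_{\mathbb R^2}\beta_0(U_a)\,dy .
$$
The function $m$ is $C^1$, by differentiable dependence on the initial value. Multiplying $(\rho U_a')'=-\rho\beta_0(U_a)$ by $\rho U_a'$ and integrating, we get
$$
m(a)^2=8\pi\int_{\mathbb R^2}\int_0^{U_a}\beta_0(t)\,dt\,dy\le8\pi a\,m(a).
$$
So $0<m(a)\le8\pi a$, and $m$ is not constant. Fix $a$ with $m'(a)\ne0$. Then $\partial_aU_a$ is a radial solution of the linearized equation which is regular at the origin and grows logarithmically.

Now set
$$
U(y)=\frac{U_a(R_a|y|)}{m(a)},\qquad\beta(t)=\frac{R_a^2}{m(a)}\,\beta_0(m(a)t),\qquad w_0=\beta(U).
$$
Then $-\Delta U=w_0$, $\int w_0=1$, and $U=-\frac1{2\pi}\log|y|$ for $|y|\ge1$. Thus $U=\mathcal Nw_0$, and $(w_0,0,0)$ solves (5.11) with $h=k=0$.

We apply the implicit function theorem at this solution. System (5.11) is $C^1$ in all variables, and its linearization in $(w,\mu,\lambda)$ is a compact perturbation of the identity of $X\times\mathbb R^2$. It is therefore enough to prove injectivity.

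Let $(\dot w,\dot\mu,\dot\lambda)$ be in the kernel, and set $\phi=\mathcal N\dot w+\dot\mu+\dot\lambda y_1$ on $\mathbb R^2$. Then $\dot w=\beta'(U)\phi$ is supported in $\{|y|\le1\}$. Its mass and first moments vanish, by the constraints and by evenness. Hence $\phi$ is smooth and
$$
-\Delta\phi=\beta'(U)\phi\quad\text{in }\mathbb R^2,\qquad\phi=\dot\mu+\dot\lambda y_1+O(|y|^{-2})\quad\text{as }|y|\to\infty .
$$
Expand $\phi=\sum_{p\ge0}\phi_p(\rho)\cos p\vartheta$. For each $p$, the solutions of the corresponding ordinary differential equation which are bounded at the origin form a one-dimensional space.

- For $p=0$, this space is spanned by the rescaled function $\partial_aU_a$, which is unbounded. Thus $\phi_0=0$ and $\dot\mu=0$.
- For $p=1$, it is spanned by $U'$, which equals $-1/(2\pi\rho)$ for $\rho\ge1$. Since $\phi_1=\dot\lambda\rho+O(\rho^{-2})$, we get $\dot\lambda=0$ and $\phi_1=0$.
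- For $p\ge2$, the quotient $q=\phi_p/U'$ satisfies $(\rho U'^2q')'=(p^2-1)U'^2q/\rho$. It tends to zero as $\rho\to0$, because $\phi_p=O(\rho^2)$ and $U''(0)<0$. It also tends to zero as $\rho\to\infty$. By the maximum principle, $q=0$.

Therefore the kernel is trivial. We obtain a $C^1$ solution map with $\|w-w_0\|+|\mu|+|\lambda|\le C(\|h\|+\|k\|)$. For $\delta_0$ small we have $1+k>0$, and the argument of $\beta$ is negative on $\{2\le|y|\le3\}$, where $U\le-\frac{\log2}{2\pi}$. This gives the remaining assertions. ∎

#### 5.4.2 Proof of Theorem 4.1

Throughout the proof, $\eta\le1/12$, and the constants do not depend on $\eta$, on $n$ or on the data.

**Expansion near a core.** Let $\ell_j\in[L_j/2,2L_j]$. Let $w_j\in X$ satisfy $0\le w_j\le C_0$, $\int w_j=1$ and $w_j=0$ for $|y|\ge2$. Define $\omega$ by (4.1), and let $\psi$ be the stream function of the flow generated by $(\omega,W)$. By (H4),
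$$
\varepsilon_j\le\eta\,\Gamma_jd_j^2/W. \tag{5.12}
$$
Write $\psi=\psi_j+\tilde\psi_j$, where $\psi_j$ is the contribution of the $j$-th term of (4.1). Both functions are even in $z$, so
$$
\nabla\tilde\psi_j(x_j)=(-r_j\tilde V_j,0)
$$
for some number $\tilde V_j$. By (2.3), the second derivatives of $G$ are $O(|x-\bar x|^{-2})$ on compact sets. Using (4.2) and (5.12), we get
$$
|\tilde V_j-V_j|\le C\sum_{k\ne j}\frac{\Gamma_k\varepsilon_k}{d_k^2}\le C\eta,\qquad\sup_{D_j}|\nabla^2\tilde\psi_j|\le\frac{CW}{d_j^2}. \tag{5.13}
$$
By (5.12) again, for $y\in\mathbb D$,
$$
\nabla_y\frac{\tilde\psi_j(x_j+\varepsilon_jy)}{\Gamma_jr_j}=-\frac{\varepsilon_j\tilde V_j}{\Gamma_j}\,(1,0)+O(\eta\varepsilon_j). \tag{5.14}
$$

For the self-induced part, (2.3) gives
$$
\frac{\psi_j(x_j+\varepsilon_jy)}{\Gamma_jr_j}=\frac1{r_j}\int\Big[\frac{A_1}{2\pi}\big(\ell_j-\log|y-y'|\big)+A_2\Big]w_j(y')\,dy',
$$
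where $A_1,A_2$ are evaluated at $(x_j+\varepsilon_jy,\,x_j+\varepsilon_jy')$. Here
$$
A_1=r_j+O(\varepsilon_j),\qquad\nabla_yA_1=\tfrac{\varepsilon_j}2(1,0)+O(\varepsilon_j^2),\qquad\nabla_yA_2=O(\varepsilon_j).
$$
Since $\varepsilon_j\ell_j\le1$, we infer
$$
\nabla_y\frac{\psi_j(x_j+\varepsilon_jy)}{\Gamma_jr_j}=\nabla\mathcal Nw_j+\frac{\varepsilon_j\ell_j}{4\pi r_j}\,(1,0)+O(\varepsilon_j). \tag{5.15}
$$
Adding (5.14) and (5.15), we can write, for $y\in\mathbb D$,
$$
\frac{\psi(x_j+\varepsilon_jy)}{\Gamma_jr_j}=c_j+\mathcal Nw_j(y)+\varepsilon_j\Big(\frac{\ell_j}{4\pi r_j}-\frac{\tilde V_j}{\Gamma_j}\Big)y_1+\varepsilon_j\hat H_j(y). \tag{5.16}
$$
The constant $c_j$ is fixed by $\hat H_j(0)=0$. For an absolute constant $C_1$, the function $\hat H_j$ belongs to
$$
\mathcal Y:=\{H\in X:\ H(0)=0,\ \operatorname{Lip}H\le C_1\}.
$$

**The fixed point.** Consider the set
$$
\mathcal K:=\prod_{j=1}^n\big(\mathcal Y\times[L_j/2,2L_j]\big),
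$$
which is convex and compact in $(X\times\mathbb R)^n$. Given $(H_j,\ell_j)_j\in\mathcal K$, apply Lemma 5.2 with
$$
h=\varepsilon_jH_j,\qquad k=\varepsilon_jy_1/r_j .
$$
This is allowed if $3(C_1+1)\eta\le\delta_0$. We obtain $(w_j,\mu_j,\lambda_j)$, with $|\lambda_j|\le C\varepsilon_j$. With these profiles, define $\tilde V_j$ and $\hat H_j\in\mathcal Y$ as above, and set
$$
\hat\ell_j:=4\pi r_j\Big(\frac{\tilde V_j}{\Gamma_j}+\frac{\lambda_j}{\varepsilon_j}\Big).
$$
By (H4), $L_j\ge4\pi r_j/\Gamma_j$ and $L_j\ge2\log(1/\eta)$. Thus (5.13) gives
$$
|\hat\ell_j-L_j|\le C\eta L_j+C\le L_j/2,
$$
provided $\eta$ is a sufficiently small absolute constant.

Hence $(H_j,\ell_j)_j\mapsto(\hat H_j,\hat\ell_j)_j$ maps $\mathcal K$ into itself. This map is continuous, because the solution map of Lemma 5.2 is continuous and each $\varepsilon_j$ is bounded away from zero on $\mathcal K$. By Schauder's theorem it has a fixed point.

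At the fixed point, (5.16) becomes
$$
\frac{\psi(x_j+\varepsilon_jy)}{\Gamma_jr_j}=c_j+\mathcal Nw_j+\lambda_jy_1+\varepsilon_jH_j .
$$
Since $1+\varepsilon_jy_1/r_j=r/r_j$, equation (5.11) now reads
$$
\frac\omega r=\frac{\Gamma_j}{r_j\varepsilon_j^2}\,\beta\Big(\frac\psi{\Gamma_jr_j}-c_j+\mu_j\Big)\qquad\text{in }D_j .
$$
By (2.1) and interior elliptic regularity, $\psi$ and $\omega$ are smooth inside each $D_j$. Moreover, $\omega$ vanishes near $\partial D_j$ and outside the discs. So $\omega\in C_c^\infty(\Pi)$, and $\omega/r$ is locally a smooth function of $\psi$. The flow is therefore a smooth unforced solution.

Finally, the bound on $\|w_j\|_{C^1}$ follows from (5.11), since $\mathcal Nw_j$ and $H_j$ are uniformly Lipschitz on $\mathbb D$. ∎

## 6. Appendix

We first recall the weak-type inequality of Fefferman and Stein [13].

**Theorem 6.1.** *Let $\mathcal M$ be the Hardy–Littlewood maximal operator on $\mathbb R$. For all measurable functions $a_j$ and all $\lambda>0$,*
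$$
\Big|\Big\{\Big(\sum_j(\mathcal Ma_j)^2\Big)^{1/2}>\lambda\Big\}\Big|\le\frac C\lambda\int_{\mathbb R}\Big(\sum_j|a_j|^2\Big)^{1/2}dt .
$$

The next lemma is the dual form of Trudinger's inequality [21].

**Lemma 6.1.** *Let $g$ be supported in a disc $D\subset\mathbb R^2$. Then, for every $\delta>0$,*
$$
\|g\|_{H^{-1}(\mathbb R^2)}\le C_D\Big(\delta+\int_D|g|\log^{1/2}\big(e+|g|/\delta\big)\,dx\Big).
$$

*Proof.* Trudinger's inequality provides $c,C_D>0$ such that $\int_De^{c\phi^2}\le C_D$ whenever $\|\phi\|_{H^1(\mathbb R^2)}\le1$. For $a,b\ge0$ we have
$$
ab\le C\,a\log^{1/2}(e+a/\delta)+C\delta e^{cb^2}.
$$
Indeed, the first term dominates $ab$ if $e^{cb^2/2}\le e+a/\delta$, and the second one does otherwise. Take $a=|g|$ and $b=|\phi|$, and integrate over $D$. ∎

The last lemma is an elementary case of Delort's theorem [8]. The proof is the symmetrization argument of Ref. [20].

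**Lemma 6.2.** *For every $\varphi\in C_c^\infty(\mathbb R^2)$ there is $C_\varphi>0$ such that*
$$
\Big|\int\varphi\,(\partial_1\phi-i\partial_2\phi)^2\,dx\Big|\le C_\varphi\|\Delta\phi\|_{L^1}^2
$$
*for all real, compactly supported $\phi\in H^1(\mathbb R^2)$ with $\Delta\phi\in L^1$.*

*Proof.* By mollification we may assume that $\phi$ is smooth. Identifying $\mathbb R^2$ with $\mathbb C$, we have
$$
(\partial_1\phi-i\partial_2\phi)(x)=\frac1{2\pi}\int\frac{\Delta\phi(a)}{x-a}\,da .
$$
The function $T(a)=\int\frac{\varphi(x)}{x-a}\,dx$ is globally Lipschitz. By partial fractions and Fubini's theorem, the integral in the statement equals
$$
\frac1{4\pi^2}\iint\frac{T(a)-T(b)}{a-b}\,\Delta\phi(a)\,\Delta\phi(b)\,da\,db ,
$$
and the estimate follows. ∎
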